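\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{mcor}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GIT}{M^{\mathrm{GIT}}}
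\newcommand{\git}{/\!\!/}

\begin{document}

\title{On canonical limits of quartic threefolds and their K-moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Fano $3$-folds with canonical singularities that are limits of smooth quartic $3$-folds. Apart from $(2,4)$-complete intersections in $\PP(1^5,2)$, they form a single family of $3$-folds whose anticanonical system has a base curve. We determine the K-stability of every member of this family: it is governed by the GIT stability of six binary forms of degrees $2,5,6,8,9,12$, the degrees of the Weyl group of $E_6$. The resulting GIT quotient is a complete $44$-dimensional divisor in the K-moduli space of quartic $3$-folds. The K-moduli stack is smooth along this divisor, and near it the K-moduli space is a weighted blow-up of the GIT moduli space of quartics at one point.
\end{abstract}

\maketitle

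\section{Introduction}

K-semistable Fano varieties of dimension $n$ and anticanonical volume $v$ are parametrised by an Artin stack $\mathcal{M}^{\mathrm{Kss}}_{n,v}$ of finite type. It has a projective good moduli space $M^{\mathrm{Kps}}_{n,v}$, whose points are the K-polystable varieties; see \cite{Xu}. For hypersurfaces one would like to compare this space with the GIT moduli space. The two agree for cubics, and smooth Fano quartics are K-stable in every dimension; see \cite{LiuXu} and the references there. The K-moduli space of quartics, however, is not a GIT moduli space of quartics, and its boundary is not understood even in dimension~$3$.

\subsection{Limits of quartic $3$-folds}
Let $M\subset M^{\mathrm{Kps}}_{3,4}$ be the closure of the locus of smooth quartic $3$-folds, and let $\GIT$ be the GIT moduli space of quartic $3$-folds. These are birational varieties of dimension $45$. Abban, Cheltsov, Kasprzyk, Liu and Petracci \cite{ACKLP} showed that $M$ has points which are not $(2,4)$-complete intersections in $\PP(1^5,2)$. They found a closed $42$-dimensional locus of $(2,2,4)$-complete intersections in $\PP(1^5,2^2)$, each with two non-canonical points. They also pointed to an $18$-dimensional locus of quadruple covers coming from \cite{ADL}.

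We find all the limits that have canonical singularities. Give the ring $\CC[s,t,x,w,y,z]$ two gradings:
\[
\begin{array}{c|cccccc}
 & s&t&x&w&y&z\\ \hline
\text{degree}&0&0&1&1&2&3\\
\text{weight}&1&1&-3&0&-2&-3
\end{array}
\]
Let $V_i$ be the space of binary forms of degree $i$ in $s,t$. For $a_i\in V_i$ consider the equation
\begin{equation}\label{eq:main}
z^2=y^3+\big(a_2x^2w^2+a_5x^3w+a_8x^4\big)y+a_0x^2w^4+a_3x^3w^3+a_6x^4w^2+a_9x^5w+a_{12}x^6 .
\end{equation}
Let $R$ be the weight zero part of the quotient ring, graded by degree. We call $\Proj R$ a \emph{monogonal model}.

\begin{mthm}\label{thm:A}
A Fano $3$-fold with canonical singularities is a limit of smooth quartic $3$-folds if and only if it is a $(2,4)$-complete intersection in $\PP(1^5,2)$ or a monogonal model.
\end{mthm}

\subsection{The monogonal divisor}
If $a_0\neq0$, a change of the coordinate $w$ gives $a_0=1$ and $a_3=0$. We write $X_a$ for the resulting model, where
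\[
a=(a_2,a_5,a_6,a_8,a_9,a_{12})\in V\coloneqq V_2\oplus V_5\oplus V_6\oplus V_8\oplus V_9\oplus V_{12}.
\]
For $x=1$ the equation is then the semiuniversal deformation of the $E_6$ singularity, with parameters varying over $\PP^1$. Our main result settles the K-stability of all monogonal models.

\begin{mthm}\label{thm:B}
A monogonal model with $a_0=0$ is not K-semistable. The $3$-fold $X_a$ is K-semistable, K-polystable or K-stable if and only if $a\in V$ is, respectively, semistable, polystable or stable for $\SL_2$.
\end{mthm}

Thus $X_a$ is K-unstable exactly when there is a point of $\PP^1$ at which every $a_i$ vanishes to order greater than $i/2$. In particular, K-semistable monogonal models degenerate in $M$ only to monogonal models.

Identify $\PP^3$ with the space of binary cubics, let $u$ be the discriminant, and let
\[
Q_0=\{u=w^4\}\subset\PP^4
\]
be the quadruple cover branched along the tangent developable of the twisted cubic. This quartic is GIT polystable, and $V$ is a Luna slice at the corresponding point $o\in\GIT$ (Lemma~\ref{lem:slice}). Grade $\CC[V]$ so that the coordinates on $V_i$ have degree $i$. Let $\widetilde M\to\GIT$ be the weighted blow-up at $o$ defined by this grading.

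\begin{mthm}\label{thm:C}
\begin{enumerate}
\item The stack $\mathcal{M}^{\mathrm{Kss}}_{3,4}$ is smooth at every K-semistable limit of smooth quartic $3$-folds that has canonical singularities.
\item The K-polystable monogonal models form a closed prime divisor $D\subset M$, and $D\cong\Proj\CC[V]^{\SL_2}$.
\item The birational map $\widetilde M\dashrightarrow M$ is an isomorphism from a neighbourhood of the exceptional divisor onto a neighbourhood of $D$.
\end{enumerate}
\end{mthm}

\begin{mcor}
There is a Zariski neighbourhood $U$ of $o$ in $\GIT$ such that a GIT semistable quartic $3$-fold lying over $U$ is K-semistable if and only if it does not lie over $o$.
\end{mcor}

These results do not describe the whole of $M$. We do not decide the K-stability of every singular $(2,4)$-complete intersection, and we do not classify the non-canonical limits.

\subsection{Overview of the proof}
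Gorenstein Fano $3$-folds with anticanonical base points were classified by Jahnke and Radloff \cite{JR}, and the anticanonical geometry in \S\ref{sec:classification} goes back to their work. We derive the equation \eqref{eq:main} directly. We smooth it to a quartic using Cayley's syzygy for the binary cubic and Popov's horospherical contraction \cite{Popov}.

The closest earlier result is due to Ascher, DeVleming and Liu \cite{ADL}. They showed that, in the K-moduli of quartic surfaces, the tangent developable is replaced by a divisor of unigonal K3 surfaces lying on a degeneration $X_u$ of $\PP^3$. The quadruple covers of $X_u$ are the models with $a_2=a_5=a_6=a_9=0$.

The general $X_a$ is not such a cover, and we treat its K-stability directly in \S\ref{sec:stability}. It is a double cover of a toric variety. As in the method of Abban and Zhuang \cite{AZ}, we use bases compatible with two filtrations, one of which comes from a monomial order. An estimate for the plane curve singularities adjacent to $E_6$ leaves a single inequality to be checked, and that inequality is the Hilbert--Mumford criterion. In \S\ref{sec:moduli} we compute the deformations of $X_a$ and prove Theorem~\ref{thm:C}.

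\subsection*{Notation and conventions}
We work over $\CC$, and Fano varieties are klt. A \emph{limit} of smooth quartic $3$-folds is a Fano variety that is the special fibre of a $\QQ$-Gorenstein family, over a smooth curve, whose general fibre is a smooth quartic $3$-fold. Quartic $3$-folds count as $(2,4)$-complete intersections.

\section{The monogonal models}\label{sec:models}

\subsection{Geometry and isomorphisms}
Equation \eqref{eq:main} defines a hypersurface $X'$ in a $\PP(1,1,2,3)$-bundle over $\PP^1$. It avoids the singular locus of the bundle. Write $\pi\colon X'\to\PP^1$ for the projection and $H$ for the class of degree $1$ and weight $0$. Adjunction gives $-K_{X'}=H$, and $H^3=4$. The section ring of $H$ is $R$. The morphism $X'\to X=\Proj R$ contracts only the curve $\{x=y=z=0\}$, and we call its image $P$.

\begin{lemma}\label{lem:geometry}
For every $a\in V$, the model $X_a$ is a Gorenstein canonical Fano $3$-fold. The germ $(X_a,P)$ is analytically isomorphic to $(X_0,P)$, equivariantly for the stabiliser of $a$ in $\SL_2$. It is an isolated singularity of embedding dimension $11$, and its space $T^1_P$ of first order deformations has dimension $1$.
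\end{lemma}

\begin{proof}
On $\{x\ne0\}$ a fibre of $\pi$ is a member of the semiuniversal deformation of $E_6$. On $\{x=0\}$ its only singularity is the $A_2$ point $x=y=z=0$. So all the fibres have Du Val singularities, and $X'$ is Gorenstein and canonical. The same then holds for its anticanonical model $X_a$.

In the chart $w=1$ the equation reads $z^2=y^3+x^2\varepsilon$, where $\varepsilon$ has weight zero and $\varepsilon(P)=1$. Replacing $x$ by $x\sqrt\varepsilon$ identifies the germ with the quotient of $\{(z-x)(z+x)=y^3\}\times\bA^2_{s,t}$ by $\Gm$. This is an isolated Gorenstein toric singularity with four invariant prime divisors. Its maximal ideal is minimally generated by $xV_3$, $yV_2$ and $zV_3$. By Altmann \cite{Altmann}, an isolated Gorenstein toric $3$-fold singularity defined by an $N$-gon has $\dim T^1=N-3$.
\end{proof}

The group $\GL_2$ acts on $V$ by substitution in $s,t$. In particular, a scalar $\sigma$ acts by $(\sigma\cdot a)_i=\sigma^ia_i$.

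\begin{lemma}\label{lem:iso}
Up to the involution $z\mapsto-z$, every isomorphism $X_a\cong X_b$ is induced by an element of $\GL_2$ that takes $a$ to $b$. In particular, $\dim\Aut(X_a)$ is the dimension of the stabiliser of $a$ in $\GL_2$.
\end{lemma}

\begin{proof}
The space $H^0(-K_{X_a})$ is spanned by $xV_3$ and $w$. So the anticanonical image is the cone over a twisted cubic, and its rulings recover the pencil $\langle s,t\rangle$ and the fibration $\pi$. After applying an element of $\GL_2$, we have an isomorphism of the graded algebras $\bigoplus_k\pi_*\cO(kH)$ over $\PP^1$. The equation has no term linear in $z$ and none quadratic in $y$, so the isomorphism has the form
\[
x\mapsto\alpha x,\qquad w\mapsto\beta w+c(s,t)x,\qquad y\mapsto\gamma y,\qquad z\mapsto\delta z .
\]
The normalisation $a_0=1$, $a_3=0$ gives $c=0$ and $\delta^2=\gamma^3=\alpha^2\beta^4$. The two gradings define a torus which acts trivially on $X'$. Using it, and rescaling $s,t$, we can arrange that $\alpha=\beta=\gamma=1$.
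\end{proof}

\subsection{Smoothing to a quartic}\label{sec:smoothing}
Let $\cS$ be the ring of polynomials in the four coefficients of a binary cubic. Give the isotypic component of type $V_m$ in $\cS_k$ the value $(3k-m)/2$. This defines a decreasing multiplicative filtration $\mathcal F$ of $\cS$. By \cite{Popov},
\[
\gr\cS=\bigoplus_m\mathrm{Cov}_m\otimes V_m
\]
as rings, where $\mathrm{Cov}_m$ is the space of covariants of order $m$. The algebra of covariants is generated by the cubic $x$, its Hessian $y$, their Jacobian $z$, and the discriminant $u$. These have degrees $1,2,3,4$ and orders $3,2,3,0$. After scaling, the only relation is Cayley's syzygy $z^2=y^3+x^2u$; see \cite{GY}. So $\gr\cS$ is the weight zero part of
\[
\CC[s,t,x,y,z,u]/(z^2-y^3-x^2u),
\]
where $u$ has degree $4$ and weight $0$. Hence $R$ is the quotient of the domain $(\gr\cS)[w]$ by
\begin{equation}\label{eq:phi}
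\varphi=u-\big(a_0w^4+a_3xw^3+(a_2y+a_6x^2)w^2+(a_5xy+a_9x^3)w+a_8x^2y+a_{12}x^4\big).
\end{equation}

The isotypic decomposition identifies $\gr\cS$ with $\cS$ as an $\SL_2$-module, so $\varphi$ can also be read as a quartic form on $\PP^4$. When $a_0=1$ and $a_3=0$, we denote its zero locus by $Q_a$.

\begin{prop}\label{prop:smoothing}
Every monogonal model with canonical singularities is a limit of smooth quartic $3$-folds. There is a flat projective family over $V\times\bA^1$ whose fibre over $(a,\sigma)$ is $X_a$ if $\sigma=0$ and is $Q_{\sigma\cdot a}$ otherwise.
\end{prop}

\begin{proof}
Let $\mathcal R=\bigoplus_{\nu\in\mathbb Z}\tau^{-\nu}\mathcal F^\nu\cS$ be the Rees algebra. Lift $\varphi$ to $\Phi\in\mathcal R[w]$ by multiplying each isotypic component of value $\nu$ by $\tau^{-\nu}$. Since $\varphi$ is not a zero divisor, the algebra $\mathcal R[w]/(\Phi+\tau\psi)$ is flat over $\CC[\tau]$ for every quartic form $\psi$. For general $\psi$ its general fibre is a smooth quartic. The special fibre is Gorenstein when it is canonical, so the first assertion follows.

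For the second assertion take $\psi=0$ and $\tau=\sigma^2$. The covariants $x,y,u$ have values $0,2,6$. Multiplying $\Phi$ by $\sigma^{12}$ and replacing $w$ by $\sigma^{-3}w$ gives the equation of $Q_{\sigma\cdot a}$.
\end{proof}

\subsection{Classification}\label{sec:classification}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A $(2,4)$-complete intersection is smoothed by perturbing its equations. Together with Proposition~\ref{prop:smoothing}, this gives one implication. Conversely, let $X$ be a limit with canonical singularities, and set $H=-K_X$. For $k\geq0$ the numbers $h^0(X,kH)$ are those of a quartic $3$-fold, so they are given by a polynomial in $k$.

\emph{Step 1: $X$ is Gorenstein.}
Apply Reid's Riemann--Roch formula \cite{YPG} on a crepant terminal model of $X$. The difference $h^0(kH)-h^0((k-1)H)$ equals a polynomial minus
\[
\sum\frac{\overline{kb}\,(r-\overline{kb})}{2r}.
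\]
The sum is over the points $\frac1r(1,-1,b)$ of the basket, and the bar denotes the residue modulo $r$. This periodic function is a polynomial, and it vanishes for divisible $k$, so it is zero. Hence the basket is empty and the terminal model is Gorenstein. Then $K_X$ is Cartier by the base point free theorem.

\emph{Step 2: the K3 section.}
A general member $S=\{w=0\}$ of $|H|$ is a K3 surface with Du Val singularities \cite{Reid}. Since $H^1(X,kH)=0$ for all $k$, we have $R(X,H)/(w)=R(S,H|_S)$. By Saint-Donat \cite{SD} there are two cases. If $|H|_S|$ is base point free, then $R(S,H|_S)$ is the ring of a $(2,4)$-complete intersection in $\PP(1^4,2)$. Lifting generators and relations shows that $X$ is a $(2,4)$-complete intersection in $\PP(1^5,2)$.

Otherwise $S\to\PP^1$ is a Weierstrass fibration with section $Z$ and fibre $E$, and $|H|_S|=Z+|3E|$. Assume this from now on. The base scheme of $|H|$ is the smooth curve $Z$. The surface $S$ is smooth along $Z$, and therefore so is $X$. On the blow-up of $Z$, the system $|H|$ defines a morphism to $\PP^4$. A general hyperplane section of the image is a twisted cubic, so the image is a smooth cubic scroll or the cone over a twisted cubic. The fibres of the exceptional divisor over $Z$ map to a moving family of lines, hence to the rulings.

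If the image is the smooth scroll, its projection to $\PP^1$ therefore descends to a morphism $X\to\PP^1$. The class $F$ of a fibre is Cartier, with $F\cdot H^2=1$ and $F^2\cdot H=0$. It extends to nearby fibres of the smoothing because $H^2(\cO_X)=0$. A smooth quartic $3$-fold has no such class, so the image is the cone.

\emph{Step 3: the fibration.}
The rulings define a pencil $\langle s,t\rangle$ of Weil divisors $F$ without fixed part. The space $H^0(H)$ is spanned by $w$ and $xV_3$, for a section $x$ of $H-3F$. The pencil has no base point on $S\smallsetminus Z$, because a general hyperplane misses the vertex. It has none on $Z$ either. Indeed, at such a point all the sections in $xV_3$ would vanish to order at least three, whereas together with $w$ they generate the ideal of a smooth curve. As $S$ is ample, the base locus of the pencil is finite.

Let $X'=\Proj_X\bigoplus_k\cO_X(kF)$ be the small modification on which $F$ is relatively ample. Then $F$ is nef on $X'$, and $F^2\cdot H=E^2=0$. If two members of the pencil met, they would meet along exceptional curves. This would give $F^3>0$ and hence $F^2\cdot H>0$. So the pencil defines a morphism $\pi\colon X'\to\PP^1$, which extends the elliptic fibration of $S$.

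\emph{Step 4: the equation.}
Set $\cA=\bigoplus_{k\geq0}\pi_*\cO(kH)$. By Kawamata--Viehweg vanishing, $R^1\pi_*\cO(kH)=0$ for $k\geq0$. So $\cA/(w)$ is the corresponding algebra of the Weierstrass fibration $S$. That algebra is generated by $\cO(3)$, $\cO(2)$ and $\cO(3)$ in degrees $1$, $2$ and $3$, with one relation of degree $6$. Thus, locally on $\PP^1$, the algebra $\cA$ has generators $x,w,y,z$ and one sextic relation, in which $z^2$ and $y^3$ have unit coefficients.

Completing the square and the cube determines $y$ and $z$ up to units. They therefore span global subbundles $\cO(2)\subset\cA_2$ and $\cO(3)\subset\cA_3$. The sections $x$ and $w$ give $\cA_1=\cO(3)\oplus\cO$. The relation becomes
\begin{equation}\label{eq:weierstrass}
z^2=y^3+fy+g,\qquad f\in H^0\big(\Sym^4\cA_1(-4)\big),\quad g\in H^0\big(\Sym^6\cA_1(-6)\big).
\end{equation}
Expanding $f$ and $g$ in $x$ and $w$ gives \eqref{eq:main}, and $R(X,H)=H^0(\PP^1,\cA)=R$.
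\end{proof}

\section{K-stability of the models}\label{sec:stability}

\subsection{Reduction to a toric variety}
The quotient of $X'$ by $z\mapsto-z$ is a toric $\PP(1,1,2)$-bundle $Y'\to\PP^1$, with Cox coordinates $s,t,x,w,y$. The branch divisor $B$ is defined by the right hand side of \eqref{eq:main}, and $-K_{Y'}-\frac12B=H$. Let $Y'\to Y$ be the small contraction given by $H$. By \cite{LZ,Zhuang}, the $3$-fold $X$ is K-semistable, or K-polystable, if and only if the pair $(Y,\frac12B)$ is.

For a divisorial valuation $v$ on $Y'$, write
\[
\beta(v)=A_{Y'}(v)-\tfrac12v(B)-S(v),
\]
where $A$ is the log discrepancy and $S$ is the expected vanishing order with respect to $H$. We use two criteria. The pair is K-semistable if and only if $\beta(v)\geq0$ for all $v$ \cite{Fujita,Li}. It is K-polystable if $\beta(v)>0$ for all $v$ invariant under a given reductive group of automorphisms \cite[Corollary~4.14]{Zhuang}.

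The space $H^0(Y',kH)$ has a basis of monomials $s^ht^{h'}x^iw^ly^j$ with $i+l+2j=k$ and $h+h'=3i+2j$. The point $(\lambda_1,\lambda_2,\lambda_3)=(i,2j,l)/k$ ranges over the standard triangle, with density proportional to $3\lambda_1+\lambda_2$ in the limit. For the uniform measure on the triangle, the means of $\lambda_p$, $\lambda_p^2$ and $\lambda_p\lambda_q$ with $p\ne q$ are $\frac13$, $\frac16$ and $\frac1{12}$. So the mean exponents, divided by $k$, converge to
\begin{equation}\label{eq:barycentre}
s,t:\ \tfrac{13}{16},\qquad x:\ \tfrac7{16},\qquad w:\ \tfrac14,\qquad y:\ \tfrac5{32}.
\end{equation}
For a monomial valuation $v$, the number $S(v)$ is the corresponding linear combination of its weights.

Let $p$ be a point of $\PP^1$, and choose coordinates with $p=\{s=0\}$. For $a\in V$ set
\[
\mu_p(a)=\min_i\frac{\ord_p(a_i)}{i}.
\]
By the Hilbert--Mumford criterion, $a$ is semistable if and only if $\mu_p(a)\leq\frac12$ for all $p$. It is stable if and only if these inequalities are all strict. For rational $0<\mu\leq\mu_p(a)$, let $e_\mu$ be the monomial valuation on the chart $t=x=1$ with weights $(1,3\mu,4\mu)$ in $(s,w,y)$. Then $e_\mu(B)=12\mu$, so
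\begin{equation}\label{eq:HM}
\beta(e_\mu)=(1+7\mu)-6\mu-\Big(\frac{13}{16}+\frac{11}8\mu\Big)=\frac3{16}(1-2\mu).
\end{equation}
We show below that no other valuation needs to be tested.

\subsection{An estimate in the plane}
We repeatedly use the openness of log canonicity in families. If a pair with a marked point degenerates under a one-parameter subgroup to a pair that is log canonical at the limit point, then it is log canonical at the marked point.

Order the monomials $w^ly^j$ first by $3l+4j$ and then by $j$. The \emph{leading monomial} of a polynomial is its largest monomial. For an effective $\QQ$-divisor on $\bA^2$ we allow rational exponents.

\begin{lemma}\label{lem:plane}
There is a constant $c_0>1$ with the following property. Let $C\subset\bA^2$ be a curve
\[
y^3+w^4+b_2yw^2+b_5yw+b_6w^2+b_8y+b_9w+b_{12}=0,\qquad b_i\in\CC .
\]
Let $\Theta$ be an effective $\QQ$-divisor with leading monomial $w^\omega y^\eta$, where $\omega\leq\frac14$ and $\eta\leq\frac5{32}$. Then $(\bA^2,\frac12C+c_0\Theta)$ is log canonical, except possibly at the origin when all the $b_i$ vanish.
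\end{lemma}

\begin{proof}
Fix a point $q$, other than the excluded one, and a line $\ell=\{y=\lambda w+\lambda'\}$ through $q$. Choose positive weights on $w,y$ that select the leading monomials of $\Theta$ and $\ell$. The corresponding one-parameter subgroup moves $q$ to the origin. It degenerates $4\Theta+\frac38\ell$ to
\[
4\omega\{w=0\}+\big(4\eta+\tfrac38\big)\{y=0\},
\]
whose coefficients are at most $1$. So $(\bA^2,4\Theta+\frac38\ell)$ is log canonical at $q$. For every divisorial valuation $v$ whose centre contains $q$, we obtain $v(\Theta)\leq\frac14A(v)$ and
\[
A(v)-\tfrac12v(C)-v(\Theta)\ \geq\ \tfrac34\Big(A(v)-\tfrac23v(C)+\tfrac18v(\ell)\Big).
\]
It is enough to bound the bracket below by a fixed positive multiple of $A(v)$. For this it suffices to show that the bracket is positive on the exceptional curves of a log resolution of $C$ at $q$. The strict transform of $\ell$ can be ignored, since it enters with the favourable sign.

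The curve $C$ is a fibre of the semiuniversal deformation of $E_6$. If $C$ is singular at $q$, the singularity is therefore of type $A_1,\dots,A_5$, $D_4$ or $D_5$. In all these cases except $D_5$, the log canonical threshold is at least $\frac23$. The bracket is then at least $\frac18$ on every exceptional curve.

Suppose that $q$ is of type $D_5$. The equation of the tangent cone contains $y^3$, so its double line has the form $y=\lambda w+\lambda'$. Take $\ell$ to be this line. The three exceptional curves of the minimal log resolution have
\[
A=2,\,3,\,5,\qquad \ord C=3,\,4,\,8,\qquad \ord\ell\geq1,\,2,\,3 .
\]
On these curves the bracket is at least $\frac18$, $\frac7{12}$ and $\frac1{24}$. There are finitely many singularity types, so $c_0$ can be chosen uniformly.
\end{proof}

\subsection{The main estimate}
Call a point of $Y'$ an \emph{$E_6$ point} if it is given by $w=y=0$ in the fibre over a common zero of all the $a_i$.

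\begin{prop}\label{prop:beta}
Let $a\in V$ be semistable. Then $\beta(v)\geq0$ for every divisorial valuation $v$. If $\beta(v)=0$, then the centre of $v$ on $Y'$ is an $E_6$ point over a point $p$ with $\mu_p(a)=\frac12$.
\end{prop}

\begin{proof}
Let $q$ be a closed point in the centre of $v$. Choose coordinates so that it lies in the fibre $F=\{s=0\}$ over $p$.

Suppose that a multiplicative total order on monomials is given, so that each section has an initial monomial. Two filtrations of a finite-dimensional vector space admit a common compatible basis. So $H^0(Y',kH)$ has a basis which is compatible with $v$, and whose initial monomials are exactly the monomials in $H^0(Y',kH)$. Let $\Delta_k\sim_\QQ H$ be the associated basis type divisor. Then $v(\Delta_k)\to S(v)$ by \cite{BJ}, and the exponents of the initial monomial of $\Delta_k$ converge to \eqref{eq:barycentre}. Multiplying $\Delta_k$ by constants tending to $1$, we may assume that these exponents are at most the numbers in \eqref{eq:barycentre}.

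If $(Y',\frac12B+c\Delta_k)$ is log canonical at $q$ for all large $k$, then $\beta(v)\geq(c-1)S(v)$. We choose the order according to the position of $q$.

\emph{Case 1: $q\notin B$.}
Take any order. A one-parameter subgroup degenerates $\Delta_k$ to a torus-invariant divisor with coefficients at most $\frac{13}{16}$. So $c=\frac{16}{13}$ works.

\emph{Case 2: $q\in B$ and $x(q)=0$.}
Then $q$ is the origin of the chart $t=w=1$, with coordinates $s,x,y$. Let the initial monomial be the one with the smallest exponent of $s$, then of $x$, then of $y$. We have $\Delta_k=hF+\Delta'$ with $h\leq\frac{13}{16}$ and $F\not\subset\operatorname{Supp}\Delta'$. Set $\Theta=\Delta'|_F$. By inversion of adjunction along $\{x=0\}$, the pair $(F,\frac{16}7\Theta+\frac9{14}\{y=0\})$ is log canonical at $q$. Put $C=B|_F$. For valuations $v'$ on $F$ with centre containing $q$, we obtain $v'(\Theta)\leq\frac7{16}A(v')$ and
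\[
A(v')-\tfrac12v'(C)-v'(\Theta)\ \geq\ \tfrac9{16}\Big(A(v')-\tfrac89v'(C)+\tfrac12v'(y)\Big).
\]
The curve $C$ is the cusp $y^3+x^2\cdot(\text{unit})=0$. The exceptional curves of its log resolution have
\[
A=2,\,3,\,5,\qquad\ord C=2,\,3,\,6,\qquad\ord y=1,\,1,\,2,
\]
and the bracket is positive on each. Hence $(F,\frac12C+c\Theta)$ is log canonical at $q$ for some $1<c\leq\frac{16}{13}$ independent of $k$. By inversion of adjunction, so is $(Y',F+\frac12B+c\Delta')$. Since $ch\leq1$, this value of $c$ works.

\emph{Case 3: $x(q)\neq0$ and $q$ is not an $E_6$ point.}
Work in the chart $t=x=1$, with coordinates $s,w,y$. Let the initial monomial be the one with the smallest exponent of $s$, with ties broken by taking the leading monomial in $w,y$. Again $\Delta_k=hF+\Delta'$, and Lemma~\ref{lem:plane} applies to $B|_F$ and $\Delta'|_F$. By inversion of adjunction, $c_1=\min\{c_0,\frac{16}{13}\}$ works.

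\emph{Case 4: $q$ is an $E_6$ point.}
Put $\mu=\mu_p(a)\in(0,\frac12]$. Select first the monomials of smallest $e_\mu$-weight, and break ties as in Case~3. Let $B^0$ and $\Delta^0$ be the divisors on $\bA^3$ defined by the parts of smallest $e_\mu$-weight in the equations of $B$ and $\Delta_k$. By degeneration, it is enough to show that $(\bA^3,\frac12B^0+c\Delta^0)$ is log canonical.

We claim that this holds outside the origin whenever $c\leq c_1$. On $\{s=0\}$ the argument of Case~3 applies, since there $B^0$ restricts to $y^3+w^4=0$. On $\{s\neq0\}$ the $\Gm$-action identifies the pair, up to an \'etale cover, with the product of $\Gm$ and the slice $\{s=1\}$. By the definition of $\mu$, the restriction of $B^0$ to this slice is a curve as in Lemma~\ref{lem:plane} with some $b_i\neq0$. Among monomials $s^hw^ly^j$ of a fixed $e_\mu$-weight, those with the smallest $h$ are those with the largest $3l+4j$. So the restriction of $\Delta^0$ to the slice also satisfies the hypothesis of Lemma~\ref{lem:plane}. This proves the claim.

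A pair on $\bA^3$ that is homogeneous for positive weights, and is log canonical outside the origin, is log canonical as soon as the weight valuation has non-negative log discrepancy. Here that log discrepancy is at least
\[
1+\mu-c\Big(\frac{13}{16}+\frac{11}8\mu\Big).
\]
By \eqref{eq:HM} we may take $c=1$ if $\mu=\frac12$, and some $c>1$ if $\mu<\frac12$.

Thus $\beta(v)\geq0$ in every case. The inequality is strict unless every closed point of the centre is an $E_6$ point with $\mu=\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $a_0=0$. On the chart $t=w=1$, let $v$ be the order of vanishing along $\{x=y=0\}$. Then $v(B)=3$, and
\[
\beta(v)=2-\tfrac32-\tfrac7{16}-\tfrac5{32}=-\tfrac3{32}<0 .
\]

Now consider $X_a$. If $a$ is unstable, then \eqref{eq:HM} gives a valuation with $\beta<0$. If $a$ is semistable, then $X_a$ is K-semistable by Proposition~\ref{prop:beta}.

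If $a$ is stable, then $\beta(v)>0$ for all $v$, so $X_a$ is K-polystable. If $a$ is polystable but not stable, then it is fixed by a maximal torus of $\SL_2$. In suitable coordinates $a_5=a_9=0$, and each remaining $a_i$ is a multiple of $(st)^{i/2}$. There are then exactly two $E_6$ points, and the involution $s\leftrightarrow t$ exchanges them. By Proposition~\ref{prop:beta}, every valuation invariant under this involution has $\beta>0$. So $X_a$ is again K-polystable.

Conversely, suppose that $X_a$ is K-polystable, and let $b$ be a polystable point in the closure of $\SL_2\cdot a$. A one-parameter subgroup degenerates $X_a$ to the K-semistable $3$-fold $X_b$, so $X_a\cong X_b$. By Lemma~\ref{lem:iso}, the point $a$ is polystable.

Finally, a K-polystable Fano variety is K-stable exactly when its automorphism group is finite. By Lemma~\ref{lem:iso}, this is equivalent to the finiteness of the stabiliser of $a$ in $\GL_2$. Some invariant of positive degree does not vanish at $a$, so the identity component of this stabiliser lies in $\SL_2$. Hence $X_a$ is K-stable exactly when $a$ is stable.
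\end{proof}

\section{K-moduli near the monogonal divisor}\label{sec:moduli}

\subsection{Deformations}

\begin{prop}\label{prop:smooth}
If $a$ is semistable, then $\mathcal M^{\mathrm{Kss}}_{3,4}$ is smooth at $X_a$.
\end{prop}

\begin{proof}
Since $X=X_a$ is Gorenstein, the tangent space to the stack is the space $T^1_X$ of first order deformations. We claim that every element of the kernel of $T^1_X\to T^1_P$ is obtained by varying $a$ in $V$.

Let $X_\epsilon$ be such a deformation. It is trivial near $P$, and $X'\to X$ is an isomorphism elsewhere, so $X_\epsilon$ lifts to a deformation $X'_\epsilon$ of $X'$. Kawamata--Viehweg vanishing gives $H^2(\cO_{X'})=0$ and $H^1(\pi^*\cO(1))=0$. Hence $\pi$ extends to $X'_\epsilon$. Since $R^1\pi_*\cO(kH)=0$ for $k\geq0$, the relative anticanonical algebra deforms flatly. As in Step~4 of \S\ref{sec:classification}, it has a presentation \eqref{eq:weierstrass} over the dual numbers, with $\cA_1$ replaced by a first order deformation of $\cO(3)\oplus\cO$.

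That deformation is given by a class $\xi\in H^1(\PP^1,\cO(-3))$. The obstruction to lifting the section $g$ is
\[
\xi\,w\,\frac{\partial g}{\partial x}\in H^1\big(\Sym^6\cA_1(-6)\big),
\]
and it must vanish. As $a_0=1$, its component along $xw^5$ is $2\xi\in H^1(\cO(-3))$. Thus $\xi=0$. The deformation is therefore given by \eqref{eq:main} with coefficients over the dual numbers, and a change of $w$ restores $a_0=1$ and $a_3=0$. This proves the claim.

The tangent space to $\GL_2\cdot a$ gives trivial deformations, and $\dim V=48$. By Lemmas~\ref{lem:geometry} and~\ref{lem:iso},
\[
\dim T^1_X\leq48-\big(4-\dim\Aut(X)\big)+1=45+\dim\Aut(X).
\]
By Proposition~\ref{prop:smoothing}, the stack has dimension at least $45$ at $X$. So equality holds, and the stack is smooth at $X$.
\end{proof}

\begin{lemma}\label{lem:saturated}
The K-polystable degeneration of a K-semistable quartic $3$-fold is not a monogonal model.
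\end{lemma}

\begin{proof}
Otherwise there is a test configuration whose general fibre is a quartic and whose central fibre is $X_a$, with $a$ polystable. By Lemma~\ref{lem:iso} and the semistability of $a$, after a base change the induced one-parameter subgroup of $\Aut(X_a)$ comes from $\SL_2$. The whole group $\SL_2$ acts on the germ $(X_0,P)$, and it acts trivially on the one-dimensional space $T^1_P$. By Lemma~\ref{lem:geometry}, our one-parameter subgroup therefore acts trivially on $T^1_P$.

The test configuration induces an equivariant deformation of $(X_a,P)$ over a line on which $\Gm$ acts non-trivially. Its first non-zero Kodaira--Spencer class would have non-zero weight, so this deformation is formally trivial. The general fibre then has a singular point of embedding dimension $11$, which is impossible for a hypersurface in $\PP^4$.
\end{proof}

\subsection{Comparison with GIT}
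Let $\Lambda\subset\GL_2$ be the group generated by $\SL_2$ and the scalar $\sqrt{-1}$.

\begin{lemma}\label{lem:slice}
The quartic $Q_0$ is GIT polystable, and the quartics $Q_a$ form a Luna slice at $Q_0$. The induced map $V\git\Lambda\dashrightarrow\GIT$ is defined and \'etale at the origin.
\end{lemma}

\begin{proof}
The form $u-w^4$ is fixed by $\SL_2$. The centraliser of $\SL_2$ in $\SL_5$ is a one-dimensional torus, which acts on $u$ and $w^4$ with weights of opposite signs. So the orbit of $u-w^4$ is closed by Luna's criterion \cite{Luna75}.

A projective automorphism of $Q_0$ preserves the singular locus, which is the twisted cubic in $\{w=0\}$. Normalise it to fix $w$. It cannot add a multiple of $w$ to the binary cubic, since no non-zero directional derivative of $u$ vanishes identically. So the stabiliser is generated by $\SL_2$ and multiplication of the binary cubic by $\sqrt{-1}$. By \eqref{eq:phi}, it acts on the family $\{Q_a\}$ through $\Lambda$.

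As $\SL_2$-modules,
\begin{gather*}
\cS_1=xV_3,\qquad\cS_2=yV_2\oplus x^2V_6,\qquad\cS_3=zV_3\oplus xyV_5\oplus x^3V_9,\\
\cS_4=uV_0\oplus y^2V_4\oplus xzV_6\oplus x^2yV_8\oplus x^4V_{12}.
\end{gather*}
The tangent space to the $\GL_5$-orbit of $u-w^4$ is isomorphic to $\mathfrak{gl}_5/\mathfrak{sl}_2$. It is the sum of $\CC w^4$, of $w^3\cS_1$, of a copy of $V_3$ in $w\cS_3$, and of a copy of $V_0\oplus V_4\oplus V_6$ in $\cS_4$. The terms of \eqref{eq:phi} indexed by $V$ span a complement. The lemma now follows from the slice theorem \cite{Luna73}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
A deformation of a Gorenstein Fano variety induces a graded deformation of its anticanonical ring, because $H^1(-kK)=0$ for $k\geq0$. So Gorenstein $(2,4)$-complete intersections are unobstructed. Assertion (1) now follows from Theorems~\ref{thm:A} and~\ref{thm:B} and Proposition~\ref{prop:smooth}. In particular, $M$ is normal at the points of $D$.

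Let $V^{\mathrm{ss}}\subset V$ be the semistable locus. The weighted blow-up of $V\git\Lambda$ at the origin is
\[
N=(V^{\mathrm{ss}}\times\bA^1)\git(\Lambda\times\Gm),
\]
where $\lambda\in\Gm$ sends $(a,\sigma)$ to $(\lambda\cdot a,\lambda^{-1}\sigma)$. Its reduced exceptional divisor is
\[
\mathcal E=\Proj\CC[V]^{\Lambda}=\Proj\CC[V]^{\SL_2},
\]
which has dimension $44$. By Lemma~\ref{lem:slice}, a neighbourhood of $\mathcal E$ in $N$ is \'etale over $\widetilde M$, and $\mathcal E$ maps isomorphically onto the exceptional divisor of $\widetilde M$.

Consider the family of Proposition~\ref{prop:smoothing}. K-semistability is open \cite{Xu}. So, by Theorem~\ref{thm:B}, the fibres are K-semistable over an invariant open set containing $V^{\mathrm{ss}}\times\{0\}$. We may shrink this set so that it is saturated. The induced morphism to $M$ is invariant, so it descends to a neighbourhood of $\mathcal E$ in $N$. It is the pullback of the birational map $\widetilde M\dashrightarrow M$. That map is therefore a morphism $\psi$ on a neighbourhood of the exceptional divisor.

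By Theorem~\ref{thm:B} and Lemma~\ref{lem:iso}, the morphism $\psi$ maps $\mathcal E$ bijectively onto $D$. Points outside $\mathcal E$ parametrise K-semistable quartics, so $\psi^{-1}(D)=\mathcal E$ by Lemma~\ref{lem:saturated}. Thus $\psi$ is birational and quasi-finite near $\mathcal E$, and its target is normal along $D$. By Zariski's main theorem, $\psi$ is an open immersion near $\mathcal E$. This proves (2) and (3).
\end{proof}

\begin{proof}[Proof of the Corollary]
The blow-up $N\to V\git\Lambda$ is proper. So the neighbourhood of $\mathcal E$ used above contains the preimage of a neighbourhood of the origin. By the slice theorem, every GIT semistable quartic over a suitable punctured neighbourhood of $o$ is then K-semistable.

Let $Q$ be a GIT semistable quartic over $o$, and choose a one-parameter family of smooth quartics specialising to $Q$. Its limit in $\widetilde M$ lies on the exceptional divisor, so its limit in $M$ lies on $D$. If $Q$ were K-semistable, this would contradict Lemma~\ref{lem:saturated}.
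\end{proof}

\subsection{Further discussion}
It was expected in \cite{ACKLP} that the quadruple covers of $X_u$ are not weighted complete intersections. This holds along the whole of $D$. Suppose that $X_a$ were a well formed weighted complete intersection, with $-K_{X_a}=\cO(k)$. The base curve $Z=\{x=w=0\}$ lies in the smooth locus and has $-K_{X_a}\cdot Z=1$. So $k=1$, and $R$ would be a complete intersection ring. But the relations of $R$ in degree two are the three quadrics containing a twisted cubic, and these do not form a regular sequence.

Two problems remain before $M$ is fully known. The first is to decide which singular quartics and double quadrics are K-semistable. The second is to classify the limits with non-canonical singularities, such as the pure $(2,2,4)$-complete intersections of \cite{ACKLP}. Canonical singularities are an open condition, so by Theorem~\ref{thm:C} the closure in $M$ of the locus of these limits is disjoint from $D$.

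\end{document}
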